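\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\lra}{\longrightarrow}
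\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{Rationality of Deformations\\ of Projective Toric Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every small deformation of a smooth projective toric variety is rational, as predicted by Orlov's conjecture on full exceptional collections. The birational map to projective space exists over any complete local base, including in positive and mixed characteristic. In characteristic~$0$, the same holds for all projective toric varieties that are smooth in codimension~$2$ and $\Q$-factorial in codimension~$3$. Neither of these two conditions can be dropped.
\end{abstract}

\tableofcontents

\section{Introduction}\label{intro_sec}

In a smooth family of complex projective varieties, rationality passes from the general fiber to the special one \cite{KT}. It need not pass in the other direction: there are rational fourfolds with irrational small deformations \cite{HPT1}. For toric manifolds, derived categories suggest that this cannot happen. A smooth projective toric variety has a full exceptional collection \cite{Ka}, and so do its small deformations \cite{Hu}. A folklore conjecture, usually attributed to Orlov, asserts that every variety with such a collection is rational. In this paper we prove that the small deformations of smooth projective toric varieties are indeed rational. We do so over an arbitrary base, and we also allow mild singularities.

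All toric varieties below are normal and split, that is, given by a fan. We call a projective toric variety $X$ over a field $k$ \textsf{admissible} if either
\begin{itemize}
\item $X$ is smooth, or
\item $k$ has characteristic $0$, and $X$ is smooth in codimension~$2$ and $\Q$-factorial in codimension~$3$.
\end{itemize}
In the second case, the two-dimensional cones of the fan are unimodular and the three-dimensional cones are simplicial. This includes all $\Q$-factorial terminal projective toric varieties.

Throughout, $R$ denotes a complete Noetherian local ring with maximal ideal $\fm$ and residue field $k$. It need not be reduced or contain a field. A \textsf{deformation} of a projective toric variety $X$ over $R$ is a flat proper $R$-scheme $\cX$ with closed fiber $X$. We write $\cO_{\cX,X}$ for the local ring of $\cX$ at the generic point of $X$. The deformation is \textsf{$R$-rational} if there is an isomorphism of $R$-algebras
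\begin{equation}\label{Rrat_e}
\cO_{\cX,X}\cong R(t_1,\ldots,t_n):=R[t_1,\ldots,t_n]_{\fm R[t_1,\ldots,t_n]},\qquad n=\dim X.
\end{equation}
Equivalently, some open subscheme of $\cX$ that meets $X$ is isomorphic to an open subscheme of~$\A^n_R$.

Deformations of complete toric varieties have been studied from several directions. Smooth toric Fano varieties are rigid \cite{BB}. Rigidity was extended to the $\Q$-factorial terminal toric Fano varieties in \cite{dFH}, and to those that are smooth in codimension~$2$ and $\Q$-factorial in codimension~$3$ in \cite{To}. Without the Fano condition there are many deformations. The first-order ones are computed in \cite{Il}, and the homogeneous first-order ones are integrated to explicit families in \cite{IV}; see also \cite{Ma,Pe}. The fibers of the families of \cite{IV} retain a torus action of complexity one and are rational by construction. A general deformation need not retain any torus action, and no comparable model for it is available. The deformation space can be obstructed \cite{IT}, reducible, and non-reduced \cite{IR}. For the more flexible relation of symplectic deformation equivalence, rational connectedness of the deformations of toric manifolds is obtained in \cite{Ta}. We are not aware of an earlier proof of rationality for arbitrary small deformations.

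\subsection{Some results}\label{results_sec}

\begin{thm}\label{complex_thm}
Let $f:\cX\lra B$ be a smooth proper morphism of complex spaces, and suppose that the fiber over $0\in B$ is a projective toric manifold.
\begin{enumerate}[label=(\alph*)]
\item All fibers over a neighborhood of $0$ are projective and rational.
\item If $f$ is a morphism of algebraic varieties and $B$ is irreducible, then all fibers of $f$ are rational.
\end{enumerate}
\end{thm}

We deduce this in Section~\ref{global_sec} from the next statement, which is the main result of the paper.

\begin{thm}\label{main_thm}
Let $X$ be an admissible projective toric variety over $k$. Every deformation $\cX$ of $X$ over $R$ is $R$-rational. In particular, each fiber of $\cX\lra\Spec R$ is rational over its own residue field.
\end{thm}

Theorem~\ref{main_thm} is a consequence of the equivariant statements of Section~\ref{estat_sec}. For $R=\Z_p$, it says that a smooth projective variety over $\Q_p$ whose reduction is a smooth projective toric variety is rational over $\Q_p$. Over a general base it has the following form.

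\begin{crl}\label{open_crl}
Let $\cX\lra B$ be a flat proper morphism of Noetherian schemes. If the geometric fiber over $b\in B$ is an admissible projective toric variety, then all geometric fibers over a Zariski neighborhood of $b$ are rational.
\end{crl}

Thus a variety that is not geometrically rational has no degeneration to an admissible toric variety.

\begin{rmk}\label{sharp_rmk}
Both conditions on the singularities are needed, already over $\mathbb C$. The cubic
$$\{z_0^3=z_1z_2z_3\}\subset\PP^4$$
is the toric variety of a simplex, and so is $\Q$-factorial. It is singular in codimension~$2$, and it deforms to smooth cubic threefolds, which are irrational \cite{CG}. The complete intersection
$$\{z_0z_1=z_2z_3=z_4z_5=z_6z_7\}\subset\PP^7$$
is singular exactly where at least two of the four pairs $(z_{2i},z_{2i+1})$ vanish. It is therefore a normal toric fourfold which is smooth in codimension~$2$. A very general intersection of three quadrics in $\PP^7$ is not even stably rational \cite{HPT2}.
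\end{rmk}

\begin{rmk}
Theorem~\ref{complex_thm} covers the manifolds that lie in one irreducible family with a toric manifold. We make no claim about manifolds that are joined to a toric one only by a chain of several families, or by a symplectic deformation.
\end{rmk}

\subsection{Outline of the paper}

Section~\ref{overview_sec} presents toric varieties as quotients $U_\chi\git G$ of open subsets of affine space and proves two vanishing statements for local cohomology. Section~\ref{equiv_sec} introduces equivariant deformations of $U_\chi$ and states the equivariant version of Theorem~\ref{main_thm}. The proofs occupy Section~\ref{pfs_sec}, which begins with their outline.

The method is to move the stability parameter $\chi$ in the direction of the canonical class and to carry the deformation along. This path is a toric minimal model program \cite{Re}, described by variation of GIT quotients \cite{Th}. Such programs are used to construct exceptional collections in \cite{Ka,BFK}, and the behavior of flips in families is studied in \cite{KM,dFH}. The weight estimate in Lemma~\ref{wall_lmm}(b) is a simple case of the one behind \cite{Te,HL}. The passage from deformations of a quotient to equivariant deformations is developed in \cite{CK} and, for toric varieties, in \cite{IR}.

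\section{Overview of toric quotients}\label{overview_sec}

We refer to \cite{CLS} for toric varieties and to \cite{Da} for a treatment over an arbitrary field. We will use that a toric variety $X$ and its dualizing sheaf $\omega_X$ are Cohen--Macaulay, and that $H^q(X,\cO_X)=0$ for $q>0$ if $X$ is complete.

\subsection{Definition and charts}\label{charts_sec}

Let $[N]=\{1,\ldots,N\}$.

\begin{dfn}
A \textsf{weight system} of rank $r$ consists of a finitely generated abelian group $\La$ of rank $r$ and elements $d_1,\ldots,d_N\in\La$ such that the $d_j$ span $\La_\R=\La\otimes\R$ and some linear function on $\La_\R$ is positive on every $d_j$.
\end{dfn}

In rank $0$ this forces $N=0$. A weight system defines a $\La$-grading of $k[x_1,\ldots,x_N]$ with $\deg x_j=d_j$, and thus an action of the diagonalizable group $G=\Spec\Z[\La]$ on $\A^N_k$. A subscript $\psi\in\La$ denotes the part of degree $\psi$. For $I\subseteq[N]$ and $\chi\in\La_\Q$, let
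$$C_I=\sum_{j\in I}\R_{\ge0}\,d_j\subseteq\La_\R,\qquad
V_I=\{x\in\A^N_k: x_j\neq0~~\forall\,j\in I\},\qquad
U_\chi=\bigcup_{\chi\in C_I}V_I.$$
We also set
$$C=C_{[N]},\qquad \theta=d_1+\ldots+d_N.$$
If $U$ is a union of sets $V_I$ and $F\subseteq U$ is an invariant closed subset, then
\begin{equation}\label{tangent_e}
H^q_F(U,T_U)_0=\bigoplus_{j=1}^N H^q_F(U,\cO_U)_{d_j}\,\frac{\partial}{\partial x_j}.
\end{equation}

Let $\chi\in C\cap\La_\Q$, and let $\psi\in\La$ map to a positive multiple of $\chi$. The set $U_\chi$ consists of the points at which some monomial of degree $m\psi$, with $m>0$, does not vanish. It has a good quotient
$$\pi_\chi:U_\chi\lra X_\chi=\Proj\bigoplus_{m\ge0}k[x_1,\ldots,x_N]_{m\psi}.$$
Here $X_\chi$ is a projective toric variety independent of the choice of $\psi$. The morphism $\pi_\chi$ is affine, and the graded pieces of $\pi_{\chi*}\cO_{U_\chi}$ are coherent.

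If $\chi$ is in the interior of $C$, some monomial of degree $m\psi$ involves every variable. In this case $V_{[N]}$ is the preimage of the open subset
\begin{equation}\label{torus_e}
\Spec k[x_1^{\pm1},\ldots,x_N^{\pm1}]_0\subseteq X_\chi.
\end{equation}
Consequently, if $\chi$ and $\chi'$ are both interior and $U_{\chi'}\subseteq U_\chi$, the induced morphism $X_{\chi'}\lra X_\chi$ is birational.

A \textsf{wall} is a hyperplane in $\La_\R$ spanned by a subset of the $d_j$. In rank $1$ the only wall is $\{0\}$, and in rank $0$ there are none. We call $\chi\in C\cap\La_\Q$ \textsf{generic} if it lies on no wall. Each cone $C_I$ is either contained in a wall or is full-dimensional with all its facets in walls. So a generic $\chi$ is interior to $C$, and $U_\chi$ does not change as long as $\chi$ crosses no wall.

Now let $X$ be a projective toric variety with invariant prime divisors $D_1,\ldots,D_N$. Its \textsf{Cox weight system} is $\La=\Cl(X)$ with $d_j=[D_j]$. If $\chi$ is an ample class, then
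$$X_\chi=X,\qquad (\pi_{\chi*}\cO_{U_\chi})_{d_j}=\cO_X(D_j),$$
and $\pi_\chi$ is a $G$-torsor over the smooth locus of $X$; see \cite{Co} and \cite[Chapters~5, 14]{CLS}. If $X$ is smooth, then $G$ is a torus.

\subsection{Walls}\label{walls_sec}

Suppose that $\chi_0\in C\cap\La_\Q$ lies on exactly one wall $H$ and that $\theta\notin H$. Choose a linear function $\la$ on $\La_\R$ with
$$\ker\la=H,\qquad\la(\theta)>0.$$
Split $[N]=J_+\sqcup J_0\sqcup J_-$ according to the sign of $\la(d_j)$; note that $J_+\neq\emptyset$. For a sufficiently small rational $\epsilon>0$, let
$$\chi_\pm=\chi_0\pm\epsilon\theta,\qquad U_0=U_{\chi_0},\qquad U_\pm=U_{\chi_\pm}.$$

\begin{lmm}\label{wall_lmm}
With this notation, the following hold.
\begin{enumerate}[label=(\alph*)]
\item Both $U_+$ and $U_-$ are contained in $U_0$, and
$$F:=U_0-U_+=\{x\in U_0:x_j=0~~\forall\,j\in J_+\}.$$
\item $H^q_F(U_0,T_{U_0})_0=0$ for all $q$.
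\item Suppose that $\chi_0$ lies on the boundary of $C$. Then $J_-=\emptyset$. The group $\La'=\{\psi\in\La:\la(\psi)=0\}$ and the elements $(d_j)_{j\in J_0}$ form a weight system of rank $r-1$, for which $\chi_0$ is generic. If $Z\subseteq\A^{J_0}_k$ is the open set attached to $\chi_0$ by this weight system, then $U_0=Z\times\A^{J_+}_k$, and the quotients of $U_0$ and $Z$ coincide.
\end{enumerate}
\end{lmm}

\begin{proof}
(a) The inclusions hold because the finitely many cones $C_I$ are closed. Suppose that $\chi_0\in C_I$. We must show that $\chi_+\in C_I$ if and only if $I\cap J_+\neq\emptyset$.

If $I\cap J_+=\emptyset$, then $\la\le0$ on $C_I$, and so $\chi_+\notin C_I$. If $I\cap J_+\neq\emptyset$, then $C_I\not\subseteq H$. No other wall contains $\chi_0$, and so $C_I$ is full-dimensional. Either $\chi_0$ is interior to $C_I$, or it lies on a single facet, which spans $H$. In the latter case $C_I$ coincides near $\chi_0$ with the half-space $\{\la\ge0\}$. In both cases $\chi_+\in C_I$.

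(b) If $\chi_0\in C_I$ and $I\cap J_+=\emptyset$, then $\chi_0\in C_{I\cap J_0}$. Thus $F$ is covered by the affine open subsets $V_I\subseteq U_0$ with $I\subseteq J_0$ and $\chi_0\in C_I$. This collection is closed under intersections. By excision, the Mayer--Vietoris spectral sequence, and \eqref{tangent_e}, it is enough to show that $H^q_{F\cap V_I}(V_I,\cO)_{d_j}=0$ for all such $I$ and all $q$ and $j$.

The group $H^q_{F\cap V_I}(V_I,\cO)$ vanishes unless $q=|J_+|$. For $q=|J_+|$, it has a basis consisting of the Laurent monomials $x^a$ with $a_i\le-1$ for $i\in J_+$ and $a_i\ge0$ for $i\notin I\cup J_+$. In particular, $a_i\ge0$ for $i\in J_-$. Since $\la(\theta)>0$,
$$\la(\deg x^a)\le-\sum_{i\in J_+}\la(d_i)<\sum_{i\in J_-}\la(d_i)\le\la(d_j)\qquad\forall\,j\in[N].$$
So none of these monomials has degree $d_j$.

(c) The point $\chi_0$ lies on a facet of $C$, and this facet must span $H$. Since $\theta\in C$, we have $\la\ge0$ on $C$, that is, $J_-=\emptyset$. It follows that $\chi_0\in C_I$ if and only if $\chi_0\in C_{I\cap J_0}$, which gives $U_0=Z\times\A^{J_+}_k$. A monomial whose degree is in $\La'$ involves only the variables indexed by $J_0$, and so the two quotients agree.

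The $d_j$ with $j\in J_0$ span $H$, because $H$ is a wall. Suppose that $\chi_0$ lay on a wall $H'\subset H$ of the smaller weight system. For $j\in J_+$, the hyperplane $H'+\R d_j$ would then be a second wall through $\chi_0$, contrary to our assumption.
\end{proof}

\begin{eg}
The Cox weight system of the Hirzebruch surface $\mathbb F_2$ is
$$d_1=d_2=(1,0),\qquad d_3=(-2,1),\qquad d_4=(0,1),\qquad\theta=(0,2).$$
The nef cone is spanned by $d_1$ and $d_4$. The deformation of $\mathbb F_2$ to $\PP^1\times\PP^1$ is given to first order by the cocycle $x_1^{-1}x_2^{-1}x_4\,\partial/\partial x_3$. It does not extend to $U_{d_4}$; the wall through $d_4$ contains $\theta$, and so Lemma~\ref{wall_lmm} does not apply there. It does extend to $U_{d_1}=(\A^2-\{0\})\times\A^2$, where it describes a deformation of a rank~$2$ vector bundle on $\PP^1$.
\end{eg}

\subsection{A small modification}\label{small_sec}

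This subsection is needed only for varieties that are not $\Q$-factorial. Let $X$ be a projective toric variety with fan $\Sigma$ and primitive ray generators $v_1,\ldots,v_N$. Let $X^\circ\subseteq X$ be the open subset defined by the simplicial cones of $\Sigma$, and let $c$ be the codimension of $X-X^\circ$.

\begin{lmm}\label{small_lmm}
There is a generic $\chi$ for the Cox weight system of $X$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The fan of $X'=X_\chi$ is a simplicial refinement of $\Sigma$ with the same rays, and $\chi$ is ample on $X'$. In particular, the toric morphism $\rho:X'\lra X$ is an isomorphism over $X^\circ$, and $X'-X^\circ$ has codimension at least~$2$ in $X'$.
\item If $U^\circ=\pi_\chi^{-1}(X^\circ)$, then $H^q_{U_\chi-U^\circ}(U_\chi,T_{U_\chi})_0=0$ for all $q<c$.
\end{enumerate}
\end{lmm}

\begin{proof}
For $a\in\Q^N$, let
$$P_a=\{u:\langle u,v_i\rangle\ge-a_i~~\forall\,i\in[N]\},\qquad\varphi_a(y)=\min_{u\in P_a}\langle u,y\rangle.$$
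Fix $a$ so that $\sum a_iD_i$ is ample. A sufficiently small parallel displacement of the facets of a polytope preserves each facet and refines the normal fan. Let $a'_i=a_i-\epsilon$ for a small rational $\epsilon>0$, and let $a''$ be a general rational point very close to $a'$. The normal fan $\Sigma'$ of $P_{a''}$ is simplicial, has the same rays as $\Sigma$, and refines the normal fans of $P_{a'}$ and $P_a$. The class $\chi=\sum a''_id_i$ is generic and satisfies (a). Moreover, the function
$$\varphi=(\varphi_{a'}-\varphi_a)/\epsilon$$
is linear on each cone of $\Sigma'$, concave on each cone of $\Sigma$, and equal to $1$ at each $v_i$.

Fix $j\in[N]$, and let $\cF=\cO_{X'}(K_{X'}-D_j)$, where $K_{X'}=-\sum D_i$. We first show that
\begin{equation}\label{Rvan_e}
R^q\rho_*\cF=0\qquad\forall\,q>0.
\end{equation}
Let $X_\sigma$ be the affine chart of a cone $\sigma\in\Sigma$, and let $u$ be a character of the torus of $X$. The function $g=u-\varphi$ is convex on $\sigma$. Let $E$ be the set of indices $i$ such that $v_i\in\sigma$ and either $g(v_i)<0$, or $i=j$ and $g(v_j)=0$. By \cite[Theorem~9.1.3]{CLS}, the $u$-eigenspace of $H^q(\rho^{-1}(X_\sigma),\cF)$ is the reduced cohomology group $\widetilde H^{q-1}(\Delta;k)$, where
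$$\Delta=\bigcup_{\tau\in\Sigma',\,\tau\subseteq\sigma}\operatorname{conv}\{v_i:v_i\in\tau,~i\in E\}.$$
If $E=\emptyset$, this group vanishes for $q>0$. Otherwise, let $\Omega$ be the set $\{y\in\sigma:g(y)<0\}$, together with the ray $\R_{>0}v_j$ if $j\in E$. This set is convex and contains $\Delta$. Write $y=\sum y_iv_i$ for the coordinates of $y$ in the simplicial fan $\Sigma'$. Since $g(v_i)\ge0$ for the rays of $\sigma$ with $i\notin E$, the formula
$$y\longmapsto\sum_{i\in E}y_iv_i\Big/\sum_{i\in E}y_i$$
defines a continuous retraction of $\Omega$ onto $\Delta$. Thus $\Delta$ is contractible, and \eqref{Rvan_e} follows.

Locally on the simplicial variety $X'$, the sheaf $\cF$ is a direct summand of the direct image of the structure sheaf of a smooth finite cover. It is therefore Cohen--Macaulay, and $R\mathcal Hom(\cF,\omega_{X'})=\cO_{X'}(D_j)$. By Grothendieck duality and \eqref{Rvan_e},
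$$R\rho_*\cO_{X'}(D_j)\cong R\mathcal Hom(\rho_*\cF,\omega_X).$$
With $W=X-X^\circ$, we obtain
$$H^q_{\rho^{-1}(W)}\big(X',\cO_{X'}(D_j)\big)\cong\Ext^q_W(\rho_*\cF,\omega_X).$$
Since $\omega_X$ is Cohen--Macaulay, its local cohomology sheaves along $W$ vanish in degrees below $c$. Hence the right-hand side vanishes for $q<c$. As $\pi_\chi$ is affine, (b) now follows from \eqref{tangent_e}.
\end{proof}

\section{Equivariant theorems}\label{equiv_sec}

\subsection{Equivariant deformations and their quotients}\label{edef_sec}

Let $R_i=R/\fm^{i+1}$. A \textsf{formal deformation} of a $k$-scheme $X$ is a sequence of flat $R_i$-schemes $X^{(i)}$, with $X^{(0)}=X$, together with isomorphisms $X^{(i+1)}\otimes_{R_{i+1}}R_i\cong X^{(i)}$.

We use Grothendieck's existence theorems in the following form \cite[III, 5.1.4, 5.4.1, 5.4.5]{EGA}. Coherent sheaves on a proper $R$-scheme are equivalent to compatible systems of coherent sheaves on its reductions modulo $\fm^{i+1}$. Morphisms between proper $R$-schemes correspond bijectively to compatible systems of morphisms between the reductions. Finally, a formal deformation of a projective scheme $X$ comes from a projective $R$-scheme if an ample line bundle lifts compatibly to all $X^{(i)}$. This last condition holds for every projective toric variety, since $H^2(X,\cO_X)=0$. The schemes and sheaves so obtained are flat over $R$ whenever their reductions are flat over the $R_i$, by the local criterion for flatness.

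\begin{dfn}
Fix a weight system, and let $U\subseteq\A^N_k$ be a union of sets $V_I$. An \textsf{equivariant formal deformation} of $U$ is a formal deformation $\cU=(U^{(i)})$ with compatible actions of $G$ on the $R_i$-schemes $U^{(i)}$ that extend the action on $U$.
\end{dfn}

Such a deformation can be restricted to any invariant open subset of $U$.

Suppose that $U=U_\chi$ with $\chi\in C\cap\La_\Q$. The preimage in $U^{(i)}$ of an affine open subset of $X_\chi$ is invariant and affine. Its coordinate ring is a $\La$-graded flat $R_i$-algebra. These rings form a sheaf
\begin{equation}\label{cA_e}
\cA^{(i)}=\bigoplus_{\psi\in\La}\cA^{(i)}_\psi
\end{equation}
on the topological space of $X_\chi$. Each summand is flat over $R_i$, and the summands are compatible with reduction. Thus $U^{(i)}\git G=(X_\chi,\cA^{(i)}_0)$ is a good quotient of $U^{(i)}$, and these quotients form a formal deformation of $X_\chi$. The sheaves $\cA^{(i)}_\psi$ are coherent on $U^{(i)}\git G$, because they are so modulo the nilpotent ideal $\fm$. We denote by
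$$\cX(\cU)\lra\Spec R$$
the deformation of $X_\chi$ that algebraizes the formal deformation $(U^{(i)}\git G)$.

\subsection{Equivariant statements}\label{estat_sec}

\begin{thm}\label{equiv_thm}
For every weight system, every generic $\chi$, and every equivariant formal deformation $\cU$ of $U_\chi$, the deformation $\cX(\cU)$ of $X_\chi$ is $R$-rational.
\end{thm}

There is no assumption here on the characteristic or on the singularities of $X_\chi$. This generality is needed even for smooth $X$, since the proof passes through singular quotients. The next statement reduces Theorem~\ref{main_thm} to Theorem~\ref{equiv_thm}.

\begin{prp}\label{lift_prp}
Let $X$ be an admissible projective toric variety, and let $\rho:X_\chi\lra X$ be as in Lemma~\ref{small_lmm}. For every deformation $\cX$ of $X$ over $R$, there are an equivariant formal deformation $\cU$ of $U_\chi$ and an $R$-morphism $\cX(\cU)\lra\cX$ that restricts to $\rho$ on the closed fibers.
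\end{prp}

\section{Proofs}\label{pfs_sec}

\subsection{Outline}\label{outline_sec}

The proof of Theorem~\ref{equiv_thm} rests on three lemmas. The first carries a deformation across a wall. The second shows that the birational type is unaffected at an interior wall. The third treats the wall at which the dimension of the quotient may drop.

\begin{lmm}\label{ext_lmm}
Let $U\subseteq U'$ be unions of sets $V_I$ such that $H^2_{U'-U}(U',T_{U'})_0=0$. Every equivariant formal deformation of $U$ is the restriction of an equivariant formal deformation of $U'$.
\end{lmm}

\begin{lmm}\label{bir_lmm}
Let $\cX'$ and $\cX$ be deformations over $R$ of projective toric varieties $X'$ and $X$. If an $R$-morphism $\cX'\lra\cX$ restricts to a birational morphism $X'\lra X$, then it induces an isomorphism $\cO_{\cX,X}\cong\cO_{\cX',X'}$.
\end{lmm}

\begin{lmm}\label{last_lmm}
In the situation of Lemma~\ref{wall_lmm}(c), let $\cU_0$ be an equivariant formal deformation of $U_0$, and let $\cU_+$ be its restriction to $U_+$.
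\begin{enumerate}[label=(\alph*)]
\item There is an equivariant formal deformation $\mathcal Z$ of $Z$, for the weight system $(\La',(d_j)_{j\in J_0})$, such that $\cX(\mathcal Z)=\cX(\cU_0)$.
\item If $\cX(\cU_0)$ is $R$-rational, then so is $\cX(\cU_+)$.
\end{enumerate}
\end{lmm}

Lemmas~\ref{ext_lmm} and~\ref{bir_lmm} are proved in Section~\ref{cross_sec}, Lemma~\ref{last_lmm} in Section~\ref{last_sec}, and Proposition~\ref{lift_prp} in Section~\ref{lift_sec}.

\begin{proof}[Proof of Theorem~\ref{equiv_thm}]
We use induction on the rank $r$. If $r=0$, then $U_\chi=\Spec k$ and $\cX(\cU)=\Spec R$.

Let $r\ge1$. For distinct walls $H$ and $H'$, the subspace $(H\cap H')+\R\theta$ is proper. We move $\chi$ slightly, without changing $U_\chi$, so that it lies in none of these subspaces. Each point
$$\chi(t)=\chi-t\theta$$
then lies on at most one wall. A wall met by this line does not contain $\theta$, because it does not contain $\chi$. Some linear function is positive on every $d_j$, and so $\chi(t)\notin C$ for large $t$. Let
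$$0<t_1<\ldots<t_m$$
be the positive times at which $\chi(t)$ lies both in $C$ and on a wall. They are rational. The point $\chi(t)$ is interior to $C$ for $0\le t<t_m$, and $\chi(t_m)$ lies on the boundary of $C$.

We apply Section~\ref{walls_sec} to $\chi_0=\chi(t_l)$ for $l=1,\ldots,m$ in turn. The set $U_+$ at $t_1$ is $U_\chi$, and the set $U_-$ at $t_l$ is the set $U_+$ at $t_{l+1}$. Suppose that we are given an equivariant formal deformation $\cU_+$ of $U_+$ at $t_l$; for $l=1$ we take $\cU_+=\cU$. By Lemmas~\ref{wall_lmm}(b) and~\ref{ext_lmm}, it extends to an equivariant formal deformation $\cU_0$ of $U_0$.

If $l<m$, let $\cU_-$ be the restriction of $\cU_0$ to $U_-$. The open inclusions induce compatible morphisms of the quotients over each $R_i$, and hence $R$-morphisms
$$\cX(\cU_+)\lra\cX(\cU_0)\longleftarrow\cX(\cU_-).$$
Both are birational on the closed fibers, by \eqref{torus_e}. By Lemma~\ref{bir_lmm}, $\cX(\cU_+)$ is $R$-rational if and only if $\cX(\cU_-)$ is. We proceed to the next wall with $\cU_-$.

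If $l=m$, then $\cX(\cU_0)$ is $R$-rational by Lemma~\ref{wall_lmm}(c), Lemma~\ref{last_lmm}(a), and the inductive assumption. By Lemma~\ref{last_lmm}(b), so is $\cX(\cU_+)$. Therefore $\cX(\cU)$ is $R$-rational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
Proposition~\ref{lift_prp}, Theorem~\ref{equiv_thm}, and Lemma~\ref{bir_lmm} give \eqref{Rrat_e}. Thus some open subscheme $\mathcal W\subseteq\cX$ that meets $X$ is isomorphic to an open subscheme of $\A^n_R$. By flatness, the image of $\mathcal W$ in $\Spec R$ is open. It contains the closed point, and so $\mathcal W$ meets every fiber. All fibers are geometrically integral, because this is an open condition in a flat proper family \cite[IV, 12.2.4]{EGA}. Hence every fiber is rational.
\end{proof}

\subsection{Crossing a wall}\label{cross_sec}

Let $\fa=\fm^{i+1}/\fm^{i+2}$ be the kernel of $R_{i+1}\lra R_i$. It is a $k$-vector space.

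\begin{proof}[Proof of Lemma~\ref{ext_lmm}]
We first recall the obstruction theory. Let $U^{(i)}$ be an equivariant deformation of $U$ over $R_i$, and let $V_I\subseteq U$. Homogeneous lifts of $x_1,\ldots,x_N$ identify the coordinate ring of $U^{(i)}|_{V_I}$ with the graded ring
$$R_i[x_1,\ldots,x_N][x_j^{-1}:j\in I].$$
Hence $U^{(i)}|_{V_I}$ has an equivariant lifting to $R_{i+1}$, and any two such liftings are isomorphic. The automorphism group of a lifting is $H^0(V_I,T)_0\otimes\fa$. The usual \v{C}ech argument \cite[Section~10]{Ha} now gives a class in $H^2(U,T_U)_0\otimes\fa$ that vanishes exactly when $U^{(i)}$ lifts. It also shows that $H^1(U,T_U)_0\otimes\fa$ acts transitively on the isomorphism classes of liftings, if there are any. The same applies to $U'$, compatibly with restriction.

By our assumption, the restriction map
$$H^q(U',T_{U'})_0\lra H^q(U,T_U)_0$$
is surjective for $q=1$ and injective for $q=2$. Let $(U^{(i)})$ be the given deformation, and suppose that $U^{(i)}$ has been extended to $U'^{(i)}$. The obstruction to lifting $U'^{(i)}$ restricts to zero on $U$, and so it vanishes. Choose a lifting. Its restriction to $U$ differs from $U^{(i+1)}$ by a class in $H^1(U,T_U)_0\otimes\fa$. After changing the lifting by a preimage of this class, its restriction is isomorphic to $U^{(i+1)}$ as a lifting of $U^{(i)}$. The lemma follows by induction on $i$.
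\end{proof}

We will use the following consequence of Nakayama's lemma twice. Let $O$ be a Noetherian local $R$-algebra with maximal ideal $\fm O$, and let $h:M\lra M'$ be a map of finite $O$-modules. Then
\begin{equation}\label{Nak_e}
M'\text{ is flat over }R\text{ and }h\otimes_Rk\text{ is bijective}\quad\Longrightarrow\quad h\text{ is bijective}.
\end{equation}
Indeed, $h$ is surjective by Nakayama's lemma. Flatness then gives $(\ker h)\otimes_Rk=0$, and so $\ker h=0$.

\begin{proof}[Proof of Lemma~\ref{bir_lmm}]
Let $O=\cO_{\cX,X}$. The scheme $\cX'\times_\cX\Spec O$ is proper over the local ring $O$, and its closed fiber is the generic point of $X'$. It is therefore finite over $O$ and local, so that it equals $\Spec\cO_{\cX',X'}$. The map $O\lra\cO_{\cX',X'}$ reduces modulo $\fm$ to the isomorphism $k(X)\lra k(X')$. It is bijective by \eqref{Nak_e}.
\end{proof}

\subsection{The last wall}\label{last_sec}

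\begin{proof}[Proof of Lemma~\ref{last_lmm}]
Let $Y=X_{\chi_0}$ and $\cY=\cX(\cU_0)$, and let $\cA^{(i)}$ be the sheaves \eqref{cA_e} of $\cU_0$. Recall that $U_0=Z\times\A^{J_+}_k$ and that $\la(d_j)>0$ for $j\in J_+$.

(a) The subalgebra $\bigoplus_{\psi\in\La'}\cA^{(i)}_\psi$ is flat over $R_i$ and compatible with reduction. For $i=0$ it is the direct image of $\cO_Z$ under the affine morphism $Z\lra Y$. The relative spectra of these $\La'$-graded algebras thus form an equivariant formal deformation $\mathcal Z$ of $Z$. Its sheaves of invariants are the $\cA^{(i)}_0$, and so $\cX(\mathcal Z)=\cY$.

(b) For each $\psi\in\La$, the sheaves $\cA^{(i)}_\psi$ are the reductions of a coherent sheaf $\cA_\psi$ on $\cY$ that is flat over $R$. The multiplication maps algebraize as well. We obtain graded $\cO_\cY$-algebras
$$\cA=\bigoplus_{\psi\in\La}\cA_\psi,\qquad\cB=\bigoplus_{m\ge0}\cA_{m\theta}.$$
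We first show that
\begin{equation}\label{Proj_e}
\cX(\cU_+)\cong\Proj_\cY\cB.
\end{equation}

By Gordan's lemma, $\cB\otimes_Rk$ is generated over $\cO_Y$ in degrees at most some $m_0$. For each $m$, consider the quotient of $\cA_{m\theta}$ by the products of elements of degrees at most $m_0$. It is a coherent sheaf on $\cY$ that vanishes along $Y$, and so it is zero, since $\cY$ is proper over $R$. Hence $\cB$ is finitely generated and $\Proj_\cY\cB$ is proper over $R$.

We claim that $U_+$ is the set of points of $U_0$ at which some local section of some $\cA^{(0)}_{m\theta}$, with $m>0$, does not vanish. Since $\la(\theta)>0$, all these sections vanish on $Z\times\{0\}=U_0-U_+$. At a point of $U_+$, there are non-vanishing monomials whose degrees in $\La_\Q$ are $e\chi_+$ and $e\chi_0$ for some $e>0$. A suitable power of their ratio is a section of the required kind. This proves the claim.

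It follows that $\Proj(\cB\otimes_RR_i)$ is a good quotient of $U_+^{(i)}$. Good quotients are categorical, and so it is canonically isomorphic to $U_+^{(i)}\git G$. These isomorphisms algebraize to \eqref{Proj_e}.

We next compute the stalk $A$ of $\cA$ at the generic point of $Y$. Its graded pieces are finite modules over $O=\cO_{\cY,Y}$ and are flat over $R$. Let $A'=\bigoplus_{\psi\in\La'}A_\psi$. By \eqref{torus_e} applied to $Z$,
$$A'\otimes_Rk=k[x_j^{\pm1}:j\in J_0]\otimes_{k[x_j^{\pm1}:j\in J_0]_0}k(Y),\qquad
A\otimes_Rk=(A'\otimes_Rk)[x_j:j\in J_+].$$
Let $\La''\subseteq\La'$ be the subgroup generated by the $d_j$ with $j\in J_0$. If $\psi\in\La'-\La''$, then $A_\psi=0$ by Nakayama's lemma. If $\psi\in\La''$, lift a Laurent monomial of degree $\psi$ and its inverse to elements of $A_\psi$ and $A_{-\psi}$. The product of the lifts is a unit in $O$. Thus $A_\psi$ is a free $O$-module of rank one, generated by a unit of $A$.

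For each $j\in J_+$, lift $x_j$ to $y_j\in A_{d_j}$. These elements define a graded homomorphism to $A$ from a polynomial ring over $A'$. The graded pieces of this polynomial ring are finite over $O$, since $\la(d_j)>0$ for $j\in J_+$. The homomorphism is bijective modulo $\fm$, and so \eqref{Nak_e} gives
$$A=A'[y_j:j\in J_+].$$

Choose a unit $b\in A'$ of degree $\sum_{j\in J_0}d_j$, so that $b\prod_{j\in J_+}y_j\in A_\theta$. By \eqref{Proj_e}, the locus where this element does not vanish is an open subscheme of $\cX(\cU_+)\times_\cY\Spec O$ with coordinate ring
$$A'[y_j^{\pm1}:j\in J_+]_0=\bigoplus_{a\in L}A_{-\deg y^a}\,y^a,\qquad\text{where}\quad L=\{a\in\Z^{J_+}:\deg y^a\in\La''\}.$$
Choose a basis $a_1,\ldots,a_s$ of the free abelian group $L$ and units $b_l\in A'$ of degree $-\deg y^{a_l}$. With $w_l=b_ly^{a_l}$, this coordinate ring is the Laurent polynomial ring $O[w_1^{\pm1},\ldots,w_s^{\pm1}]$.

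The generic point of $X_{\chi_+}$ corresponds to the prime ideal of this ring generated by $\fm$. If $O\cong R(t_1,\ldots,t_p)$, the local ring at this point is $R(t_1,\ldots,t_p,w_1,\ldots,w_s)$.
\end{proof}

\subsection{Lifting a deformation to the quotient presentation}\label{lift_sec}

We keep the notation of Lemma~\ref{small_lmm} and assume that $X$ is admissible. Thus $X-X^\circ$ is empty or has codimension $c\ge4$. Let $\fg$ be the Lie algebra of $G$ over $k$. The next lemma collects known facts; part~(b) is Schlessinger's rigidity of quotient singularities \cite{Sch}.

\begin{lmm}\label{known_lmm}
\begin{enumerate}[label=(\alph*)]
\item Restricting invariant vector fields to invariant functions gives an exact sequence
$$0\lra\fg\otimes\cO_{X^\circ}\lra(\pi_{\chi*}T_{U^\circ})_0\lra T_{X^\circ}\lra0,$$
where $T_{X^\circ}$ is the sheaf of derivations.
\item If $\sigma\in\Sigma$ is simplicial, any two liftings to $R_{i+1}$ of a deformation of the affine chart $X_\sigma$ over $R_i$ are isomorphic.
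\item $H^2(X^\circ,\cO_{X^\circ})=0$.
\end{enumerate}
\end{lmm}

\begin{proof}
(a) The group $G$ is smooth over $k$, since it is a torus or the characteristic is $0$. Over the smooth locus, the sequence is the Atiyah sequence of a $G$-torsor. All three sheaves are reflexive, and so are the direct images of their restrictions to the smooth locus. The first higher direct image of $\cO$ from the smooth locus vanishes, because $X^\circ$ is Cohen--Macaulay and smooth in codimension~$2$. So the sequence remains exact on $X^\circ$.

(b) This is clear if $X_\sigma$ is smooth. Otherwise the characteristic is $0$. Two liftings differ by an element of $\Ext^1(\Omega_{X_\sigma},\cO)\otimes\fa$; see \cite[Section~10]{Ha}. Since $X_\sigma$ is normal, $\Ext^1(\Omega_{X_\sigma},\cO)$ injects into $H^1(X_\sigma^{\rm sm},T)$. Write $X_\sigma=M/\Gamma$, where $M$ is smooth and affine and the finite group $\Gamma$ acts freely on the preimage $M'$ of $X_\sigma^{\rm sm}$. The complement of $M'$ has codimension at least~$3$, and so
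$$H^1(X_\sigma^{\rm sm},T)=H^1(M',T_M)^\Gamma=0.$$

(c) Since $X$ is Cohen--Macaulay and $c\ge4$, this group equals $H^2(X,\cO_X)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lift_prp}]
Let $X^{(i)}=\cX\otimes_RR_i$. We first construct an equivariant formal deformation $(U^{\circ(i)})$ of $U^\circ$ with compatible isomorphisms
\begin{equation}\label{quot_e}
U^{\circ(i)}\git G\cong X^{(i)}|_{X^\circ}.
\end{equation}
This step is a form of the comparison in \cite{CK,IR}.

Suppose that $U^{\circ(i)}$ has been constructed. The preimage of the chart $X_\sigma$ of a simplicial cone is one of the sets $V_I$. Over each such chart, choose an equivariant lifting to $R_{i+1}$. By Lemma~\ref{known_lmm}(b), its quotient can be identified with $X^{(i+1)}|_{X_\sigma}$, compatibly with \eqref{quot_e}.

On each overlap $X_{\sigma\cap\tau}$, choose an isomorphism between the two liftings. It induces an automorphism of $X^{(i+1)}|_{X_{\sigma\cap\tau}}$, which is given by a section of $T_{X^\circ}\otimes\fa$. The overlap is affine, and so Lemma~\ref{known_lmm}(a) allows us to change the isomorphism so that this automorphism is the identity. The failure of the resulting isomorphisms to agree on triple overlaps is a \v{C}ech $2$-cocycle with values in $\fg\otimes\cO_{X^\circ}\otimes\fa$. It is a coboundary by Lemma~\ref{known_lmm}(c). After one more correction, the local liftings glue to the required $U^{\circ(i+1)}$.

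By Lemmas~\ref{small_lmm}(b) and~\ref{ext_lmm}, the deformation $(U^{\circ(i)})$ extends to an equivariant formal deformation $\cU=(U^{(i)})$ of $U_\chi$. Let $X'^{(i)}=U^{(i)}\git G$. Its structure sheaf has a finite filtration with quotients $\cO_{X'}$. The variety $X'$ is normal, and $X'-X^\circ$ has codimension at least~$2$. Hence regular functions on $X'^{(i)}$ extend uniquely across $X'-X^\circ$.

Restriction to $X^\circ$, followed by \eqref{quot_e} and this extension, defines compatible homomorphisms
$$\cO_{X^{(i)}}\lra\rho_*\cO_{X'^{(i)}}$$
that reduce to $\rho^*$ modulo $\fm$. They give morphisms $X'^{(i)}\lra X^{(i)}$ lifting $\rho$. These algebraize to an $R$-morphism $\cX(\cU)\lra\cX$.
\end{proof}

\subsection{Families over a global base}\label{global_sec}

\begin{proof}[Proof of Corollary~\ref{open_crl}]
After shrinking $B$, all fibers are geometrically integral. By \cite[$0_{\rm III}$, 10.3.1]{EGA}, there is a flat local homomorphism from $\cO_{B,b}$ to a complete Noetherian local ring $R$ whose residue field is an algebraic closure of $k(b)$. The map $\Spec R\lra\Spec\cO_{B,b}$ is surjective. By Theorem~\ref{main_thm}, the fiber over each generization of $b$ becomes rational after a field extension. It is therefore geometrically rational.

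Let $B'$ be the closure of the set of points whose geometric fibers are not rational. Suppose that an irreducible component $B''$ of $B'$ contains $b$. The generic point of $B''$ is a generization of $b$, and so its fiber is rational over a finite extension of $k(B'')$. Spreading out the birational map shows that the geometric fibers over a dense open subset of $B''$ are rational. This contradicts the definition of $B'$. Thus $B-B'$ is the required neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{complex_thm}]
(a) Let $L$ be a very ample line bundle on the toric fiber $X$. Since $H^1(X,\cO_X)$ and $H^2(X,\cO_X)$ vanish, the exponential sequence shows that $L$ extends to the preimage of a neighborhood of $0$. Since $H^1(X,L)=0$, its sections extend as well. After shrinking $B$, they embed the family in $\PP^M\times B$ for some $M$. The family is then induced by a holomorphic map from $B$ to a Hilbert scheme of $\PP^M$. The claim follows from Corollary~\ref{open_crl}, applied to the universal family at the point $[X]$.

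(b) We use \cite[Theorem~1]{KT}: if the generic fiber of a smooth proper family over a smooth connected complex curve is rational, then so is every closed fiber. Given $b\in B$ other than $0$, choose an irreducible curve in $B$ through $0$ and $b$. By Corollary~\ref{open_crl}, the fiber over its generic point becomes rational over a finite extension of its function field. Pull the family back to the normalization of the curve in this extension. The theorem just quoted shows that the fiber over $b$ is rational.
\end{proof}

\end{document}
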